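\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Ellipses and topological entropy in algebraic symplectic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

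\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the symplectic billiard in a strongly convex algebraic oval has zero topological entropy if and only if the oval is an ellipse, provided that the complexified curve has no ramphoid branch. This covers every nonsingular curve, every curve with only nodes and ordinary cusps, and every table whose support function is a trigonometric polynomial. No genericity and no closeness to an ellipse are assumed. In each of these non-elliptic tables, separatrices split at infinitely many resonances accumulating on the boundary. We deduce that, in the smooth and in the analytic category, every member of a generic compact family of tables has positive entropy. This strengthens a theorem of Baracco, Bernardi and Gaiv\~ao.
\end{abstract}

\section{Introduction}

\noindent Two themes run through the study of classical convex billiards. One is that integrability should single out ellipses. This is known for polynomial first integrals \cite{BM,Glu}, and recent preprints \cite{OAI} obtain it when a neighbourhood of the boundary is foliated by invariant curves. The other is that typical tables are chaotic. Positive topological entropy is generic among smooth tables \cite{Cheng,BDDGT}, and it holds on an open and dense set of analytic or trigonometric polynomial tables \cite{BFLS}. Such theorems are proved by perturbing the table, so they do not decide whether a given table is chaotic. For algebraic tables, upper bounds on the entropy are given in \cite{Wein}.

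\medskip
\noindent Symplectic billiards were defined by Albers and Tabachnikov \cite{AT}. Three boundary points are consecutive in an orbit when the chord through the first and the third is parallel to the tangent at the second. Both themes have been taken up for this law. Baracco and Bernardi \cite{BB} showed that only ellipses have a phase space entirely foliated by invariant curves; see also \cite{BBN,Tsod}. Baracco, Bernardi and Gaiv\~ao \cite[Theorem D]{BBG} showed that the entropy is positive for a residual set of $C^\infty$ strongly convex tables.

\medskip
\noindent The aim of this paper is to replace this residual set by an explicit classification. We call a table \emph{algebraic} if it is a real-analytic, strongly convex closed curve lying in the zero set of a nonzero real polynomial. A local branch in $\C^2$ of the complexified curve is \emph{ramphoid} if, in suitable affine coordinates and with a uniformizing parameter $v$, it reads $(v^a+\cdots,\,v^{2a}+\cdots)$ with $a\ge2$.

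\begin{theoremA}
Let $\Gamma$ be an algebraic table whose complexification has no ramphoid branch. The symplectic billiard in $\Gamma$ has zero topological entropy if and only if $\Gamma$ is an ellipse.
\end{theoremA}

\noindent The hypothesis holds if the complex affine curve is nonsingular, or has only nodes and ordinary cusps. Nothing is required at infinity. For instance, the table $x^4+y^4+x^2+y^2=1$ has positive entropy. The hypothesis is automatic in another natural class.

\begin{theoremB}
If the support function of a strongly convex table is a trigonometric polynomial, then its symplectic billiard has positive topological entropy unless the table is a circle.
\end{theoremB}

\noindent Both results follow from a description of the dynamics near the boundary.

\begin{theoremC}
Let $\Gamma$ be a non-elliptic table as in Theorem A or B. There is $N$ such that any $N$ sufficiently large consecutive integers include a $q$ for which there is a hyperbolic periodic orbit of rotation number $1/q$ whose stable and unstable manifolds cross topologically. No neighbourhood of the boundary of rotation number $0$ is foliated by invariant closed curves.
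\end{theoremC}

\noindent We refer to Theorem~\ref{split} for a version that also applies to non-algebraic tables. Since trigonometric polynomials are dense, Theorem B shows that zero entropy has infinite codimension, in the following sense. Let $\mathcal S$ be the space of strongly convex tables with $C^r$ support function, $2\le r\le\infty$, or with support function holomorphic in a fixed strip and continuous on its closure.

\begin{theoremD}
For every compact metric space $K$, there is an open and dense set of continuous families $K\to\mathcal S$ in which every table has positive topological entropy.
\end{theoremD}

\noindent When $K$ is a point and $r=\infty$, this gives back \cite[Theorem D]{BBG}.

\medskip
\noindent In Section~\ref{s2} we continue the table to complex values of the affine arc length, up to its first singularities. Near each of them the dynamics reduces to a parabolic germ in one variable. In Section~\ref{s3} we show, by the maximum principle, that the first \'Ecalle--Voronin coefficient of this germ does not vanish. In Section~\ref{s4} we deduce that the resonance $1/q$ is an exponentially small pendulum. In Section~\ref{s5} we show that its separatrices split: otherwise a rescaled limit would be an automorphism of $\C^2$ with an impossible invariant curve. Section~\ref{s6} proves Theorems A--D.

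\medskip
\noindent Several ideas are borrowed. Complex continuation of separatrices, inner equations and time--energy coordinates go back to Lazutkin \cite{Laz,Gel}. The final contradiction is a parabolic version of Ushiki's argument \cite{Ush}. For classical billiards, complex singularities were used in \cite{DR} to treat small perturbations of ellipses, and their relation to the resonances $1/q$ was explored numerically in \cite{MRT}.

\medskip
\noindent One would like to know whether zero entropy characterizes ellipses among all smooth, or all analytic, tables. We neither prove nor disprove this. Remark~\ref{last} describes the algebraic tables that remain undecided.

\section{Symplectic billiards and their complex singularities}\label{s2}

\noindent Let $\omega$ be the determinant on $\R^2$, extended bilinearly to $\C^2$. Let $\gamma:\R/\Z\to\Gamma$ be a counterclockwise parametrization of a strongly convex table. The phase space is the annulus of pairs $t_1<t_2<t_1^*$, where $t_1^*$ is the next point with tangent parallel to $\gamma'(t_1)$. The billiard map $T(t_1,t_2)=(t_2,t_3)$ is defined by
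\begin{equation}\label{law}
\omega\big(\gamma'(t_2),\gamma(t_3)-\gamma(t_1)\big)=0 .
\end{equation}
It extends continuously to the closed annulus and is invariant under affine changes of the table \cite{AT}. With $L=\omega(\gamma(t_1),\gamma(t_2))$ and $\Lambda=-\partial_1L\,dt_1$, we have $T^*\Lambda-\Lambda=dL$. Thus $T$ preserves the area form $\omega(\gamma'(t_1),\gamma'(t_2))\,dt_1\wedge dt_2$.

We shall use the following known criterion. For two curves that are graphs of real-analytic functions, a topological crossing is a sign change of their difference.

\begin{theorem}[Burns--Weiss \cite{BW}, Katok \cite{Kat}]\label{BWK}
Let $p_0,\dots,p_n=p_0$ be hyperbolic periodic points of a $C^\infty$ surface diffeomorphism, and suppose that $W^u(p_i)$ crosses $W^s(p_{i+1})$ topologically for every $i$. Then the diffeomorphism has positive entropy on a compact invariant set. Consequently, it has a hyperbolic periodic point with a transverse homoclinic point.
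\end{theorem}

\begin{notation}
An analytic table is rescaled and parametrized by affine arc length, so that $\omega(\gamma',\gamma'')=1$ and the period is $1$. Then $\gamma'''=-k\gamma'$, where $k=\omega(\gamma'',\gamma''')$ is the affine curvature. A holomorphic map is \emph{real} if it commutes with complex conjugation. The letters $c,C$ denote positive constants that may change from line to line.
\end{notation}

\begin{definition}\label{puiseux}
An analytic table has \emph{Puiseux singularities} if, for some $0<\sigma<\infty$, the map $\gamma$ is holomorphic in $|\im t|<\sigma$ and continues across the line $\im t=\sigma$ except at $N\ge1$ points $w_1,\dots,w_N$ modulo $1$, near which
\[
\gamma'(w_j+u)=M_j\big(u^{\alpha_j-1}(1+\cdots),\ u^{\beta_j-1}(1+\cdots)\big).
\]
Here $M_j\in GL_2(\C)$, the exponents $\alpha_j<\beta_j$ are nonzero real numbers, and the dots are convergent series in a positive power of $u$ without constant term. Necessarily $\alpha_j+\beta_j=3$.
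\end{definition}

\noindent Let $\Gamma$ be algebraic, and let $X$ be the normalization of the irreducible projective curve containing it. In a local coordinate $v$ at a point of $X$, after a linear change in $\C^2$,
\[
d\gamma/dv=\big(v^{a-1}(1+\cdots),\ v^{b-1}(1+\cdots)\big),\qquad a<b .
\]
The integers $a,b$ are nonzero, because a derivative has no residue. We call $(a,b)$ the \emph{type} of the point. Ramphoid branches are the points of type $(a,2a)$ with $a\ge2$.

\begin{proposition}\label{alg}
An algebraic table that is not an ellipse has Puiseux singularities. Each $w_j$ corresponds to a point of $X$ of type $(a,b)\ne(1,2)$ with $a+b>0$, and $\alpha_j=3a/(a+b)$.
\end{proposition}

\begin{proof}
Let $X^\circ$ be the set of points of type $(1,2)$; its complement is finite. The cubic differential $\mathcal Q=\omega(\gamma_v,\gamma_{vv})\,dv^3$ has order $a+b-3$ at a point of type $(a,b)$. It defines a flat metric $|\mathcal Q|^{2/3}$ on $X^\circ$, whose completion is obtained by adding the punctures with $a+b>0$. The table lifts to $\psi:\R/\Z\to X^\circ$ with $\psi^*\mathcal Q=dt^3$. Let $|\im t|<\sigma$ be the largest strip to which $\psi$ extends holomorphically with values in $X^\circ$. The extension is a local isometry.

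Suppose that $\sigma=\infty$. Then $\psi:\C/\Z\to X^\circ$ is a covering. As $X^\circ$ is not compact, it is a cylinder and the covering is finite. Hence $\gamma$ and $k$ are Laurent polynomials in $e^{2\pi it}$. Comparing the highest and the lowest degrees in $\gamma'''=-k\gamma'$, we find that $k$ is constant. So $\Gamma$ is an ellipse.

Therefore $\sigma<\infty$, and $\psi$ extends continuously to the closed strip with values in the completion. It continues holomorphically across the boundary points that are sent to $X^\circ$. If a boundary point $w$ is sent to a puncture, choose $v$ there so that $\mathcal Q=(d\,v^{(a+b)/3})^3$. Then $v=\mathrm{const}\cdot(t-w)^{3/(a+b)}$ near $w$. This shows that such points are isolated and gives the required expansion. At least one exists, by maximality of $\sigma$.
\end{proof}

\section{Non-vanishing of the Stokes constant}\label{s3}

\noindent Fix nonzero real numbers $\alpha<\beta$ with $\alpha+\beta=3$, and set $\kappa=\beta-\alpha$. Note that $|\alpha|<\beta$. We study the billiard law on the model curve $(Z^\alpha,Z^\beta)$. For a sequence $Z_n$ put $d_n=\log(Z_{n+1}/Z_n)$. Then \eqref{law} becomes $P(d_n)=P(-d_{n-1})$, where
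\[
P(d)=\frac{e^{\beta d}-1}{\beta}-\frac{e^{\alpha d}-1}{\alpha}=\frac\kappa2\,(d^2+d^3+\cdots),\qquad P'(-d)=-e^{-3d}P'(d).
\]
The branch with $d_n$ close to $d_{n-1}$ is a germ $d_n=f(d_{n-1})$ with $f(d)=d-d^2+\cdots$. It satisfies $f^{-1}(d)=-f(-d)$, and hence $1/f(d)=1/d+1+O(d^2)$.

We recall the classical theory of such germs; see \cite{Sau}. There are unique Fatou coordinates $\Phi^\pm(d)=1/d+O(d)$, univalent in small sectors $|\arg(\pm d)|<3\pi/4$, with $\Phi^\pm\circ f=\Phi^\pm+1$. By uniqueness they are real and $\Phi^-(d)=-\Phi^+(-d)$. For $\im\tau\ll0$ the horn map is
\[
h(\tau)=\Phi^+\circ(\Phi^-)^{-1}(\tau)=\tau+\sum_{n\ge1}h_ne^{-2\pi in\tau}.
\]
We call $h_1$ the \emph{Stokes constant}. The main result of this section is the following.

\begin{theorem}\label{stokes}
If $\alpha\ne1$, then $h_1\neq0$.
\end{theorem}

\noindent Before proving it, we show how $h$ changes the step of an orbit.

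\begin{lemma}\label{energy}
Let $\im\zeta\ll0$. Let $(Z_n)_{n\in\Z}$ be an orbit of the model with $Z_n=\zeta+n+o(1)$ and $Z_{n+1}-Z_n=1+O(n^{-2})$ as $n\to-\infty$. Then $E=\lim_{n\to+\infty}(Z_{n+1}-Z_n)$ satisfies $E^{-3}=h'(\zeta+\frac12)$.
\end{lemma}

\begin{proof}
We have $1/d_n=\zeta+n+\frac12+o(1)$ as $n\to-\infty$, so $\Phi^-(d_n)=\zeta+n+\frac12$. Extend $\Phi^\pm$ along the orbit. Since $P'(f(d))f'(d)=e^{-3d}P'(d)$, the quantities $I^\pm=Z_n^3P'(d_n)/(\Phi^\pm)'(d_n)$ do not depend on $n$. As $n\to\pm\infty$ they are asymptotic to $-\kappa(Z_nd_n)^3$. So $I^-=-\kappa$ and $I^+=-\kappa E^3$. Finally, $I^-/I^+=h'(\zeta+\frac12)$.
\end{proof}

\noindent We now extend $\Phi^+$. Write $d=x+iy$, $s_\alpha=\sin(\alpha y)/\alpha$, $s_\beta=\sin(\beta y)/\beta$ and $P_\infty=1/\alpha-1/\beta$. Let $\HH$ be the upper half-plane. The points $p_+=P(\bar d)$ and $p_-=P(-d)$ satisfy
\begin{equation}\label{imp}
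\im p_\pm=e^{\pm\alpha x}\big(s_\alpha-e^{\pm\kappa x}s_\beta\big).
\end{equation}
For $0<y<\pi/\beta$ we have $0<s_\beta<s_\alpha$. In this range let $\ell$ be the curve $e^{\kappa x}=s_\alpha/s_\beta$, and let $A$ be the region $e^{\kappa x}>s_\alpha/s_\beta$. The map $P:A\to\HH$ is proper. It has no critical point, since these lie on the imaginary axis. So it is conformal; it sends $\R_+$ onto $\R_+$ and $\ell$ onto $\R_-$. Let $\mathsf d(p)$ be its inverse, and put
\[
\hat f(p)=P(-\mathsf d(p)),\qquad\text{so that}\qquad \hat f'(p)=e^{-3\mathsf d(p)} .
\]
By \eqref{imp}, $\hat f$ maps $\HH\cup\R_-$ into $\HH$. On $\R_+$ we have $0<\hat f(p)<p$. By reflection, $\hat f$ is a self-map of $\C\setminus(-\infty,0]$. By the Schwarz--Pick lemma, every orbit stays at bounded hyperbolic distance from a real one, so it tends to $0$ inside the attracting sector. Therefore $\varphi=\Phi^+\circ\mathsf d$ extends, through $\varphi\circ\hat f=\varphi+1$, to the slit plane and analytically across both sides of $\R_-$. Define
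\[
g=-\im\varphi,\qquad \theta=-\arg(-\varphi')\qquad\text{on }\overline\HH\setminus\{0\},
\]
with $\theta=0$ on $\R_+$. These functions are harmonic, $g=0$ on $\R_+$, $g>0$ on $\HH\cup\R_-$, and
\begin{equation}\label{inv}
g(p)=g(\hat f(p)),\qquad \theta(p)=\theta(\hat f(p))+3\im\mathsf d(p).
\end{equation}

\begin{lemma}\label{bdd}
The function $g$ is bounded near infinity, and $\theta$ is bounded on $\overline\HH\setminus\{0\}$.
\end{lemma}

\begin{proof}
Near $0$ we have $\theta=\frac32\arg p+o(1)$. Let $p\to\infty$. If $\alpha>0$, then $\hat f(p)\to P_\infty>0$ and \eqref{inv} applies. If $\alpha<0$, then $|\hat f(p)|\asymp|p|^{|\alpha|/\beta}$ and $3\im\mathsf d(p)=\arg p-\arg\hat f(p)+O(|p|^{-c})$. So the orbit of a large $p$ reaches a fixed compact subset of $\overline\HH\setminus\{0\}$. Along the way $g$ is constant and $\theta-\arg$ changes by a bounded amount.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stokes}]
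Let $y_*>\pi/\beta$ be as specified in the three cases below. Consider the set where $x>0$, $0<y<y_*$ and $p_\pm\in\HH$. Its part with $y<\pi/\beta$ is the cusp between the imaginary axis and $\ell$. Let $Q$ be the component containing this cusp. On $Q$ consider the harmonic function
\[
V(d)=g(p_-)-g(p_+).
\]
It vanishes on the imaginary axis, where $p_+=p_-$. It vanishes on $\ell$, where $p_-=\hat f(p_+)$.

For small $d\in Q$ we have $\varphi(p_-)=\Phi^+(d)+1$ and $\varphi(p_+)=\Phi^+(-\bar d)+1=1-\overline{\Phi^-(d)}$. Hence
\[
V=-\im\big(h(\tau)-\tau\big),\qquad \tau=\Phi^-(d).
\]
As $\ell$ is the curve $x=y^2/2+O(y^4)$, the cusp is asymptotic in the variable $\tau$ to the half-strip $0<\re\tau<\frac12$, $\im\tau\to-\infty$. If $h_1=0$, then either $V$ vanishes identically, or its leading term $-\im(h_ne^{-2\pi in\tau})$, with $n\ge2$, changes sign in this half-strip. It is therefore enough to prove that $V$ has a strict sign on $Q$.

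In each case below, $p_\pm$ stay away from $0$ when $d\in\overline Q$ stays away from $0$. So $V$ is bounded by Lemma~\ref{bdd}. By the maximum principle, it suffices to show that $V$ has a weak sign on the rest of $\partial Q$, and is not identically zero there. We use two direct computations. If $p_+$ or $p_-$ is real and $\sin\beta y\neq0$, then, for the corresponding sign,
\begin{equation}\label{realp}
p_\pm=P_\infty-\frac{e^{\pm\alpha x}}{\alpha}\,\frac{\sin\kappa y}{\sin\beta y}.
\end{equation}
On the line $y=2\pi/\kappa$,
\begin{equation}\label{ray}
p_\pm=P_\infty+e^{-2\pi i\alpha/\kappa}\big(P(\pm x)-P_\infty\big),
\end{equation}
and $0<P(-x)<P(x)$ for $x>0$.

\smallskip
\emph{Case $\alpha>1$, that is $\alpha<\beta<2\alpha$.} Take $y_*=2\pi/\beta$. By \eqref{imp}, $Q$ contains the half-strip $x>0$, $\pi/\beta\le y\le\pi/\alpha$, and it does not approach the line $y=y_*$. The rest of its boundary lies in $\pi/\alpha<y<y_*$, and there $p_-$ is real. In this range $\sin\beta y<0<\sin\kappa y$, so $p_->P_\infty>0$ by \eqref{realp}. Hence $V=-g(p_+)<0$ at these boundary points when $x>0$.

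\smallskip
\emph{Case $0<\alpha<1$, that is $\beta>2\alpha>0$.} Take $y_*=\min(\pi/\alpha,2\pi/\kappa)$, so that $2\pi/\beta<y_*\le3\pi/\beta$. Now $Q$ contains the half-strip $x>0$, $\pi/\beta\le y\le2\pi/\beta$. For $2\pi/\beta<y<y_*$ its boundary with $x>0$ consists of points where $p_+$ is real. There $\sin\kappa y<0<\sin\beta y$, so $p_+>P_\infty>0$ and $V=g(p_-)>0$.

If $\beta\le3\alpha$, then $\overline Q$ meets the line $y=y_*$ at most on the imaginary axis, and we are done. If $\beta>3\alpha$, then $y_*=2\pi/\kappa$. By \eqref{ray}, at the points of $\overline Q$ on this line,
\[
p_\pm=P_\infty+r_\pm e^{i\psi},\qquad \psi=\pi-2\pi\alpha/\kappa\in(0,\pi),\qquad 0\le r_+\le r_-\le P_\infty .
\]
The positive harmonic function $g$ vanishes on $\R_+$. So it is a positive superposition of $\im p$ and of the Poisson kernels $\im p/|p+\lambda|^2$, $\lambda\ge0$. Each of these increases along $p=P_\infty+re^{i\psi}$ for $0\le r\le P_\infty$. Hence $V\ge0$ on this part of the boundary too.

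\smallskip
\emph{Case $\alpha<0$.} Take $y_*=2\pi/\kappa<\min(2\pi/\beta,\pi/|\alpha|)$. The rest of $\partial Q$ is the half-line $J=\{y=y_*,\ x>0\}$. Now $P_\infty<0$, and \eqref{ray} gives on $J$
\[
p_\pm=P_\infty+r_\pm e^{i\psi},\qquad \psi=2\pi|\alpha|/\kappa\in(0,\pi),\qquad r_+>r_->|P_\infty| .
\]
It suffices to show that $g$ is strictly decreasing along the ray $p=P_\infty+re^{i\psi}$, $r>|P_\infty|$. On this ray
\begin{equation}\label{args}
\psi<\arg p<(\pi+\psi)/2,\qquad \partial_rg=|\varphi'|\sin(\psi-\theta).
\end{equation}
Let $m$ and $M$ be the infimum and the supremum of $\theta$ on $\R_-$. By the maximum principle, $m\arg p\le\pi\theta(p)\le M\arg p$. Consider on $Q$ the holomorphic function
\[
S(d)=3d+\log\big(-\varphi'(P(d))\big)-\log\big(-\varphi'(P(-d))\big),\qquad \im S=3y+\theta(p_+)+\theta(p_-).
\]
Its real part vanishes on the imaginary axis. It vanishes on $\ell$ too, because $\varphi'=(\varphi'\circ\hat f)\,e^{-3\mathsf d}$. Map $Q$ conformally onto a half-disc, with $J$ going to the semicircle. By reflection, $\im S$ extends to a bounded harmonic function on the disc; the singularity at the cusp is removable. So the values of $\im S$ on $\ell$ lie between its infimum and its supremum on $J$.

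On $\ell$ we have $\im S=2\theta(p_+)$, by \eqref{inv}. On $J$ we have $3y=2\pi-2\psi$. Since $m\ge0$ by \eqref{inv}, the first part of \eqref{args} gives
\[
2m\ge2\pi-2\psi+2m\psi/\pi,\qquad 2M\le2\pi-2\psi+M(\pi+\psi)/\pi .
\]
That is, $m\ge\pi$ and $M\le2\pi$. Hence $\arg p\le\theta\le2\arg p$. By \eqref{args}, $0<\theta-\psi<\pi$ on the ray, so $\partial_rg<0$. Thus $V>0$ on $J$.
\end{proof}

\section{Return maps near the boundary}\label{s4}

\noindent In this section and the next, $\Gamma$ has Puiseux singularities and $\alpha_j\ne1$ for at least one $j$. Let $h^{(j)}$ be the horn map associated with $(\alpha_j,\beta_j)$, and put
\[
\Theta_j=-\tfrac{2\pi i}{3}\,h^{(j)}_1,\qquad \Theta(q)=\sum_{j=1}^N\Theta_j\,e^{2\pi iq\re w_j}.
\]
By Theorem~\ref{stokes}, the $\Theta_j$ are not all zero. The Vandermonde matrix of the distinct numbers $e^{2\pi i\re w_j}$ is invertible. So there is $c_0>0$ such that the set $\mathcal N=\{q:|\Theta(q)|\ge c_0\}$ contains one of any $N$ consecutive integers. From now on $q\to\infty$ in $\mathcal N$, and $o(\cdot)$ refers to this limit.

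\begin{proposition}\label{return}
For large $q\in\mathcal N$ there are a number $\lambda>0$, tending to $0$, and real-analytic local coordinates $(x,y)$ on the phase space, at distance $O(1/q)$ from the boundary $t_1=t_2$, with the following properties. The map $T$ is $(x,y)\mapsto(x+1,y)$. The map $T^q$, which makes one turn around the table, is a real holomorphic map $F$. With $s=s(x)=\lambda\cosh(\pi\im x)$:
\begin{itemize}
\item[(i)] for every $R$ and all large $q$, $F^{\pm1}-\mathrm{id}$ is holomorphic, $1$-periodic in $x$, and bounded by a constant $C_R$ on $\{s\le R,\ |y|\le R\}$;
\item[(ii)] uniformly on $\{s\le1,\ |y|\le3s\}$,
\[
F^{\pm1}(x,y)=\Big(x\pm y+O(s^2),\ \ y\pm\tfrac\pi2\lambda^2\sin2\pi x+O(s^3)+o(s^2)\Big);
\]
\item[(iii)] on the real annulus $x\bmod1$, $F$ preserves an area form and has zero flux: the signed area between an essential closed curve and its image is zero.
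\end{itemize}
\end{proposition}

\noindent The proof needs some preparation. Let $\varrho(t)$ be the distance from $t$ to the singular points $w_j+\Z$ and $\bar w_j+\Z$. Let $W$ be a strip slightly wider than $|\im t|\le\sigma$, from which we remove the cones $\{w_j+u:\im u\ge|\re u|\}$, their conjugates and their integer translates. For $t\in W$, the map $\gamma$ continues to the disc of radius $c\varrho(t)$ about $t$, and $|k|\le C\varrho(t)^{-2}$ there.

The function $\mathcal P(u)=\omega(\gamma'(t),\gamma(t+u)-\gamma(t))$ solves $\mathcal P'''=-k(t+u)\mathcal P'$, and it starts with $u^2/2$. So, for $|u|\le c\varrho$,
\[
\mathcal P(u)=u^2/2+O(u^4\varrho^{-2}),\qquad \mathcal P(u)-\mathcal P(-u)=O(u^5\varrho^{-3}).
\]
The law \eqref{law} relates consecutive steps $d,d'$ by $\mathcal P(d')=\mathcal P(-d)$. Hence $d'=d+O(d^4\varrho^{-3})$. In the variables $z=qt_2$ and $e=q(t_2-t_1)$, this reads
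\begin{equation}\label{G}
T(z,e)=(z+e+G,\ e+G),\qquad |G(z,e)|\le C\varrho_q(z)^{-3},\qquad \varrho_q(z)=q\varrho(z/q).
\end{equation}
This holds for $z\in qW$, $|e|\le2$ and $\varrho_q(z)\ge C$. The inverse map obeys the same estimate.

\begin{lemma}\label{box}
Let $r\in\R$ be different from all the $\re w_j$ modulo $1$. There are $\epsilon,\epsilon'>0$ such that, for large $q$, there is a real injective holomorphic map $\Psi(\tau,E)=(z,e)$ defined for $|E-1|<\epsilon'$ and $\tau$ in
\[
\mathcal R=\{|\re\tau-qr|<\epsilon q,\ |\im\tau|<(\sigma+\epsilon)q\},
\]
with $T\Psi(\tau,E)=\Psi(\tau+1,E)$ and $\Psi=\big(E\tau+O(q^{-1}),\ E+O(q^{-2})\big)$.
\end{lemma}

\begin{proof}
We first solve $\phi(\tau+1)-\phi(\tau)=g(\tau)$ for a bounded holomorphic $g$ on $\mathcal R$. Let $\chi(\re\tau)$ be smooth, equal to $0$ on the left third of $\mathcal R$ and to $1$ on the right third, with $|\chi'|\le C/q$. Omitting the terms whose argument is outside $\mathcal R$, put
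\[
\phi_0(\tau)=\sum_{n\ge1}(\chi g)(\tau-n)-\sum_{n\ge0}\big((1-\chi)g\big)(\tau+n).
\]
This is a smooth solution. The function $\mu=\bar\partial\phi_0=\sum_n(g\bar\partial\chi)(\tau+n)$ is $1$-periodic and bounded by $C\|g\|$. Subtract from $\phi_0$ the periodic function $\iint\mu(\zeta)\cot\pi(\tau-\zeta)\,dA(\zeta)$, where the integral is over one period. We obtain a holomorphic solution $\mathsf Sg$. The operator $\mathsf S$ is linear, commutes with conjugation, and has sup norm at most $Cq$.

Look for $\Psi=(E\tau+u,E+v)$. By \eqref{G}, it is enough to solve
\[
v=\mathsf SG,\qquad u=\mathsf S(\mathsf SG+G),\qquad G=G(E\tau+u,E+v).
\]
For suitable $\epsilon'\ll\epsilon\ll1$, the point $E\tau$ is at distance at least $cq$ from the complement of $qW$. So $G$ and $\partial_eG$ are $O(q^{-3})$, and $\partial_zG=O(q^{-4})$. The system is then a contraction on the ball $\|u\|+q\|v\|\le1$. Its solution is holomorphic in $E$, real, and has the stated size. After a slight shrinking of the domain, Cauchy's estimates in the variables $(\tau/q,E)$ give injectivity.
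\end{proof}

\noindent Translate $t$ and choose $0=r_0<\re w_1<r_1<\dots<\re w_N<r_N=1$. For $j<N$, let $\Psi_j$ be given by Lemma~\ref{box} at $r_j$. Put
\begin{equation}\label{close}
\Psi_N(\tau,E)=\Psi_0(\tau-q/E,E)+(q,0),
\end{equation}
which satisfies the same estimates near $r_N$. The transition map $K_j(\tau,E)=(\tau',E')$ is defined by
\[
T^n\Psi_{j-1}(\tau,E)=\Psi_j(\tau'+n,E'),
\]
where the orbit goes from the first chart to the second. It does not depend on $n$, and we extend it so that it commutes with $\tau\mapsto\tau+1$. We write it in the variables $x=\tau$ and $y=q(1-1/E)$, and we set $\varepsilon=qe^{-2\pi\sigma q}$.

\begin{lemma}\label{kick}
Fix $R$. For large $q$, $K_j^{\pm1}$ is holomorphic on $\mathcal D_R=\{\varepsilon e^{2\pi|\im x|}\le R,\ |y|\le R\}$. There $K_j^{\pm1}-\mathrm{id}$ is the sum of its mean in $x$, which is $O(1/q)$, and of a term $O(\varepsilon e^{2\pi|\im x|})$. At $y=0$, the coefficient of $e^{-2\pi ix}$ in the second component of $K_j$ is $\varepsilon\big(\Theta_je^{2\pi iq\re w_j}+o(1)\big)$.
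\end{lemma}

\begin{proof}
Let $|y|\le R$ and $\eta=\sigma q-|\im\tau|\ge\eta_R$, where $\eta_R$ is a large constant. Take $\re\tau$ near $qr_{j-1}$, and let $(z_n,e_n)=T^n\Psi_{j-1}(\tau,E)$. Choose $n_*$ with $|\re\tau+n_*-q\re w_j|\le1$, and put $\delta_n=\eta+|n-n_*|$. We follow the orbit until it reaches the abscissa $qr_j$, so $\delta_n\le Cq$.

As long as $z_n\in qW$ and $\varrho_q(z_n)\ge c\delta_n$, summing \eqref{G} gives
\begin{equation}\label{in}
e_n=E+O(\delta_n^{-2}),\qquad z_n=E(\tau+n)+O(\delta_n^{-1})\qquad(n\le n_*),
\end{equation}
and $e_n=E+O(\eta^{-2})$ for $n\ge n_*$. Moreover $E(\tau+n)=\tau+n+O(R)$. So, if $\eta_R$ is large, the orbit crosses the abscissa $q\re w_j$ at distance at least $\eta/2$ from the singular points, and then moves on in an almost horizontal direction. By induction, the two conditions on $z_n$ persist and the orbit reaches the chart $\Psi_j$. Summing backwards from that chart, we get
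\begin{equation}\label{out}
e_n=E'+O(\delta_n^{-2}),\qquad z_n=E'(\tau'+n)+O(\delta_n^{-1})\qquad(n\ge n_*).
\end{equation}
Comparing at $n=n_*$ gives $E'-E=O(\eta^{-2})$ and $\tau'-\tau=O(q\eta^{-2})$. Thus, in the variables $(x,y)$, the periodic map $K_j-\mathrm{id}$ is $O(q\eta^{-2})$.

Taking $x$ real, we see that its mean is $O(1/q)$. Taking $\eta=\eta_R$, we see that its $n$-th Fourier coefficient is at most $Cq\,e^{-2\pi|n|(\sigma q-\eta_R)}$. Summing over $n\ne0$ gives the bound on $\mathcal D_R$. The inverse is treated by running the orbits backwards.

Now take $E=1$ and $\tau=qw_j+\zeta$ modulo $1$, with $\im\zeta\ll0$ fixed. After affine changes, the curves $Z\mapsto\gamma(w_j+Z/q)$ converge to the model $(Z^{\alpha_j},Z^{\beta_j})$. By \eqref{in}, after a shift of the index, every subsequential limit of $z_n-qw_j$ is an orbit as in Lemma~\ref{energy}. By \eqref{out}, $E'$ tends to the limiting step of that orbit. Therefore, boundedly in $\zeta$,
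\[
y'/q=1-1/E'\ \longrightarrow\ 1-(h^{(j)})'(\zeta+\tfrac12)^{1/3}=\Theta_je^{-2\pi i\zeta}+O(e^{-4\pi i\zeta}).
\]
The first Fourier coefficients converge, and $q\,e^{-2\pi i\zeta}=\varepsilon\,e^{2\pi iq\re w_j}e^{-2\pi ix}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{return}]
We use the chart $\Psi_0$. By \eqref{close} and the identity $q-q/E=y$, the map $T^q$ is the composition of $K_1,\dots,K_N$ and of the shear $(x,y)\mapsto(x+y,y)$. By Lemma~\ref{kick}, each factor and its inverse send $\mathcal D_R$ into some $\mathcal D_{R'}$, with $R'$ independent of $q$. So $F^{\pm1}-\mathrm{id}$ is bounded on each $\mathcal D_R$, and its $n$-th Fourier coefficient is $O((\varepsilon/R)^{|n|})$ for $|y|\le R$.

The mean of the first component of $F-\mathrm{id}$ is $y+O(1/q)$. We take this mean as the new coordinate $y$. Then, for bounded $y$ and bounded $\varepsilon e^{2\pi|\im x|}$,
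\begin{align*}
x'&=x+y+O\big(\varepsilon e^{2\pi|\im x|}\big),\\
y'&=y+\nu(y)+\varepsilon\big(b(y)e^{-2\pi ix}+\overline{b(\bar y)}e^{2\pi ix}\big)+O\big(\varepsilon^2e^{4\pi|\im x|}\big),
\end{align*}
where $\nu=O(1/q)$ and $b=O(1)$ are holomorphic. For real $x$, each $K_j$ is a map $\mathrm{id}+O(1/q)$ commuting with all translations in $x$, up to an error $O(\varepsilon)$. So the first harmonics add up to within $o(\varepsilon)$, and $b(0)=\Theta(q)+o(1)$.

Define $\lambda$ by $\frac\pi2\lambda^2=2\varepsilon|b(0)|$. Translate $x$ so that, at $y=0$, the first harmonics sum to $\frac\pi2\lambda^2\sin2\pi x$. Since $q\in\mathcal N$, we have $s^2\asymp\varepsilon e^{2\pi|\im x|}$. This proves (i).

The area form is $T$-invariant, so it descends to the annulus $x\bmod1$. An essential closed curve there lifts to an arc $\mathsf c$ from a point $\mathsf z$ to $T\mathsf z$. Put $\mathcal A(\mathsf c)=\int_{\mathsf c}\Lambda-L(\mathsf z)$. By Stokes' theorem, differences of $\mathcal A$ are signed areas. Since $T^*\Lambda-\Lambda=dL$, we have $\mathcal A(T\mathsf c)=\mathcal A(\mathsf c)$, and hence $\mathcal A(T^q\mathsf c)=\mathcal A(\mathsf c)$. This proves (iii).

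For bounded real $(x,y)$, the density of the area form is a constant times $1+o(1)$. This follows from Lemma~\ref{box} and from $\omega(\gamma'(t_1),\gamma'(t_2))\sim t_2-t_1$. Applying (iii) to the circles $y=\mathrm{const}\in[-1,1]$, we get $|\nu|\le o(1)(|\nu|+\varepsilon)$. So $\nu=o(\varepsilon)$ on $[-1,1]$. As $\nu''=O(1/q)$, Taylor's formula at $y=\sqrt\varepsilon$ gives $\nu'(0)=o(\sqrt\varepsilon)$. Therefore $\nu(y)=o(s^2)$ for complex $y=O(s)$. Together with $b(y)=b(0)+O(y)$, this gives (ii) for $F$, on any cone $|y|\le Cs$. The formula for $F^{-1}$ follows by inversion for small $s$, and from (i) otherwise.
\end{proof}

\section{Splitting of separatrices}\label{s5}

\noindent This section proves the main dynamical result.

\begin{theorem}\label{split}
Let $\Gamma$ be an analytic table with Puiseux singularities, and suppose that $\alpha_j\neq1$ for some $j$. For all large $q\in\mathcal N$, there is a hyperbolic periodic point $p$ of rotation number $1/q$, at distance $O(1/q)$ from the boundary, such that $W^u(p)$ crosses $W^s(Tp)$ or $W^s(T^{-1}p)$ topologically.
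\end{theorem}

\noindent We need two lemmas. Fix a small $\delta>0$, and then a much smaller $s_0>0$. Define $Y$ by $\lambda\cosh\pi Y=s_0$, and consider the convex hexagon
\[
D=\{x:\ |\re x|<3/5,\ \ |\re x|+|\im x|<Y\}.
\]

\begin{lemma}\label{graphs}
For large $q\in\mathcal N$, $F$ has a real hyperbolic fixed point $p$, and there are real holomorphic functions $g^u$ on $D$ and $g^s$ on $D+1$ with
\[
|g^{u,s}(x)-\lambda\sin\pi x|\le e^2\delta\,s(x).
\]
The graph of $g^u$ contains $p$, is mapped into itself by $F^{-1}$, and is attracted to $p$. The same holds for the graph of $g^s$, the point $p+(1,0)$ and the map $F$.
\end{lemma}

\begin{proof}
Write $x=\xi+i\upsilon$, $\eta=y-\lambda\sin\pi x$ and $m(x)=s(x)e^{-2\cos\pi\xi}$. Consider the tube $x\in\overline D$, $|\eta|\le\delta m(x)$. In it, Proposition~\ref{return}(ii) gives
\begin{align*}
x'-x&=s\big(\sin\pi\xi+i\cos\pi\xi\tanh\pi\upsilon+O(\delta)\big),\\
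\eta'&=(1-\pi\lambda\cos\pi x)\,\eta+O(s^3)+o(s^2).
\end{align*}
It follows that
\[
\frac{|\eta'|}{m(x')}\le\frac{|\eta|}{m(x)}\Big(1-\pi s\big[\cos\pi\xi\,(1+\tanh^2\pi\upsilon)+2\sin^2\pi\xi+O(\delta)\big]\Big)+O(s^2)+o(s).
\]
For $|\xi|\le3/5$, the bracket is at least $1-O(\delta)$. Since $s\le s_0\ll\delta$, we get $|\eta'|\le\delta m(x')$ for large $q$.

On $\partial D$, the displacement $x'-x$ points strictly outwards, by at least $c\lambda$. On the vertical sides this holds because $\sin(3\pi/5)>0$. On the slanted sides it holds because $|\tanh\pi\upsilon|\to1$ and $\sin\pi|\xi|+\cos\pi\xi>0.6$.

Let $\mathcal X$ be the closed convex set of real functions, holomorphic in $D$ and continuous on $\overline D$, whose graph lies in the tube. For $g\in\mathcal X$, let $f_g(x)$ be the first component of $F(x,g(x))$. By the argument principle, each point of the $c\lambda$-neighbourhood $D'$ of $D$ has exactly one preimage in $D$ under $f_g$. So the image of the graph of $g$ contains the graph of a bounded holomorphic function on $D'$, whose restriction to $\overline D$ lies in $\mathcal X$. This defines a continuous self-map of $\mathcal X$ with relatively compact image. By Schauder's theorem, it has a fixed point $g^u$.

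The map $f_{g^u}^{-1}:D'\to D$ has relatively compact image. So it has a unique fixed point, which is real and attracts all of $D$. The corresponding fixed point $p$ of $F$ has an eigenvalue of modulus larger than $1$. It is hyperbolic because $F$ preserves area.

The change $(x,y)\mapsto(x-1,-y)$ puts $F^{-1}$ in the same form as $F$. This yields $g^s$ and a fixed point $p'+(1,0)$. Both $p$ and $p'$ satisfy $x=O(\delta)$ and $y=O(\delta\lambda)$. In the variables $x$ and $\hat y=y/\lambda$, the map $(F-\mathrm{id})/\lambda$ converges to $(\hat y,\frac\pi2\sin2\pi x)$, uniformly on the complex polydisc $|x|\le\frac14$, $|\hat y|\le2$. The limit has a single, simple zero there. So $p'=p$.
\end{proof}

\begin{lemma}[after Ushiki \cite{Ush}]\label{ushiki}
A holomorphic automorphism $H$ of $\C^2$ cannot have a smooth invariant curve germ, through a fixed point, on which it acts as $v\mapsto v+av^2+\cdots$ with $a\ne0$.
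\end{lemma}

\begin{proof}
The germs of smooth complex curves in $\C^2$ form a one-dimensional complex manifold, which is Hausdorff by the identity theorem. Let $\Sigma$ be the connected component of the given germ. The inverse repelling Fatou coordinate on the curve extends, by $\iota(\tau+1)=H(\iota(\tau))$, to an injective immersion $\iota:\C\to\C^2$. Its image omits the fixed point. So it lifts to a holomorphic map $\C\to\Sigma$ that is injective but not surjective.

By Liouville's theorem, $\Sigma$ is not covered by the disc. Nor is it covered by $\C$, since injective entire functions are surjective. So $\Sigma$ is the Riemann sphere. But the projection $\Sigma\to\C^2$ is holomorphic and non-constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{split}]
Consider the real-analytic functions
\[
g^u(x)-g^s(x)\ \text{ on }\ (\tfrac25,\tfrac35),\qquad g^u(x)-g^s(x+2)\ \text{ on }\ (-\tfrac35,-\tfrac25).
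\]
They compare $W^u(p)$ with $W^s(Tp)$ and with $W^s(T^{-1}p)$, respectively.

If one of them is not identically zero, it changes sign. Indeed, suppose for example that the first is nonnegative, and choose $x_0$ near $\frac12$ where it is positive. Follow the graph of $g^u$ from $p$ to $x=x_0$, then a vertical segment, then the graph of $g^s$ up to $p+(1,0)$. This gives an essential closed curve in the annulus. The curve and its image enclose the region between the two graphs that is bounded by the segment and its image. This region has positive area and lies on one side of the curve, contradicting Proposition~\ref{return}(iii). The other cases are identical.

It remains to exclude that both functions vanish identically for infinitely many $q\in\mathcal N$. Suppose that they do. By the identity theorem, the translates of $g^u$ and $g^s$ by $2\Z$ glue to a $2$-periodic holomorphic function $g$ on $|\im x|<Y-1$. It satisfies $|g-\lambda\sin\pi x|\le e^2\delta s$. By analytic continuation, $F$ maps its graph over $|\im x|<Y-2$ into its graph.

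Introduce the variable $v=\frac\lambda2e^{-i\pi x}$. On compact subsets of $\C^*$, we have $s\to|v|$ and $\lambda\sin\pi x\to iv$. In the variables $(v,y)$,
\[
F^{\pm1}(v,y)=\big(v\,e^{-i\pi A^\pm(v,y)},\ y+B^\pm(v,y)\big),\qquad (A^\pm,B^\pm)=F^{\pm1}-\mathrm{id}.
\]
By Proposition~\ref{return}(i) and Montel's theorem, $A^\pm$ and $B^\pm$ converge on $\C^*\times\C$ along a subsequence. The limits are locally bounded near $v=0$, so they are entire. Hence $F$ converges to an automorphism $H$ of $\C^2$. By Proposition~\ref{return}(ii), the limits satisfy $A^+=y+O(v^2)$ and $B^+=O(v^2)$ on $|y|\le3|v|\le 1$. In particular, $H$ fixes the origin.

Along a further subsequence, $g$ converges on a punctured disc to a function $g_\infty$ with $|g_\infty(v)-iv|\le e^2\delta|v|$. So $g_\infty$ is holomorphic at $0$, with $g_\infty(0)=0$ and $g_\infty'(0)\ne0$. Its graph is $H$-invariant, and $H$ acts on it by
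\[
v\mapsto v-i\pi g_\infty'(0)\,v^2+\cdots .
\]
This contradicts Lemma~\ref{ushiki}.
\end{proof}

\section{Positive topological entropy}\label{s6}

\begin{proof}[Proof of Theorems A, B and C]
An ellipse is an affine image of a circle. For a circle, $T$ is the shear $(t,d)\mapsto(t+d,d)$, which has zero entropy.

Let $\Gamma$ be a non-elliptic algebraic table without ramphoid branches. By Proposition~\ref{alg}, it has Puiseux singularities. The equality $\alpha_j=1$ would mean $b=2a>0$ with $(a,b)\ne(1,2)$, which is excluded. So Theorem~\ref{split} applies. The images of the crossing under the powers of $T$ form a heteroclinic cycle, and Theorem~\ref{BWK} gives positive entropy. This proves Theorem A and, for these tables, the first assertion of Theorem C.

Suppose that a neighbourhood of the boundary were foliated by invariant closed curves. For large $q\in\mathcal N$ it contains the orbit of $p$. Orbits asymptotic to that of $p$ lie on the leaf through $p$, so this leaf contains the local stable and unstable manifolds of $p$. This is impossible for a simple curve.

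Now let the support function $\mathsf p(\vartheta)$ be a trigonometric polynomial of degree $n$. If $n\le1$, the table is a circle. Let $n\ge2$. The parametrization by the normal angle satisfies
\[
d\gamma/d\vartheta=\rho(\vartheta)(-\sin\vartheta,\cos\vartheta),\qquad \rho=\mathsf p+\mathsf p'',
\]
and it is a Laurent polynomial in $e^{i\vartheta}$. So the table is algebraic. The tangent line determines $\vartheta$ modulo $\pi$, and $\gamma(\vartheta+\pi)\not\equiv\gamma(\vartheta)$. Hence $e^{i\vartheta}$ is a coordinate on the normalization. The points $e^{i\vartheta}=0,\infty$ are poles of $\gamma$. Every other point has type $(m+1,m+2)$, where $m\ge0$ is the order of vanishing of $\rho$. So there is no ramphoid branch. Since $\rho$ has degree $n$, it has a complex zero; the curve is then singular, and is not an ellipse. Thus Theorem B and the rest of Theorem C follow from the previous case.
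\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\mathcal U\subset\mathcal S$ be the set of tables whose billiard map has a hyperbolic periodic point with a transverse homoclinic point. These tables have positive entropy. Use the normal angle as parameter in \eqref{law}. By the implicit function theorem, $T$ depends continuously on the support function, from the $C^2$ topology to the $C^1$ topology on compact subsets of the phase space. So $\mathcal U$ is open, and so is the set of families $K\to\mathcal U$.

By Theorem C and Theorem~\ref{BWK}, $\mathcal U$ contains every non-circular table with trigonometric polynomial support function. Given a continuous family $(\mathsf p_z)_{z\in K}$, replace each $\mathsf p_z$ by its Fej\'er mean of order $n\ge1$, and add $\epsilon\cos(n+1)\vartheta$. Fej\'er means converge uniformly on compact subsets of $\mathcal S$. So, for large $n$ and then small $\epsilon>0$, the new family lies in $\mathcal S$ and is as close as we wish to the old one. All its members have degree exactly $n+1\geq2$, and therefore belong to $\mathcal U$.
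\end{proof}

\begin{remark}\label{last}
Theorem~\ref{split} needs only one non-ramphoid point among $w_1,\dots,w_N$. So a non-elliptic algebraic table can have zero entropy only if all the singularities closest to it, in affine arc length, are ramphoid. In that case the model curves are parabolas and their Stokes constants vanish, so our argument gives no conclusion. It also gives none for analytic tables whose affine parametrization is entire or has a natural boundary.
\end{remark}

\end{document}
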